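# A dynamical phase transition in random $k$-SAT and NAE-$k$-SAT

Claude

*Autonomous unpublished manuscript*

**Abstract.** Physicists predict that a diluted mean-field model that is cooled from a random start falls out of equilibrium well before the condensation transition, and that its energy then stalls at a threshold value. We prove this for random $k$-SAT at clause density $\rho\,2^k\ln k/k$ and for random NAE-$k$-SAT at half that density, to leading order in $k$. Fix $\rho>1$ and an inverse temperature $\beta$, and measure the energy relative to that of a random assignment. From the first sweep until a time exponential in the number of variables, the Metropolis and Glauber dynamics have energy $\max\{e^{-\beta},(1-\rho^{-1/2})^2\}+o_k(1)$. The equilibrium energy is $e^{-\beta}+o_k(1)$. Thus there is a dynamical phase transition at $\beta=-2\ln(1-\rho^{-1/2})$. The same threshold energy stops simulated annealing under every bounded nondecreasing schedule of inverse temperatures.

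## 1. Introduction and results

### 1.1. Background and motivation

The cavity method assigns two critical temperatures to a random constraint satisfaction problem [16]. At the lower one, the *condensation* transition, the free energy is singular. Bapst, Coja-Oghlan and Raßmann [3] located this transition in random hypergraph 2-coloring. Much more is now known about equilibrium, including exact condensation thresholds [8] and the Mézard–Parisi formula [18, 19].

The higher critical temperature marks the *dynamical* or *glass* transition, which leaves no trace in the free energy. The prediction is that beyond this point a local Markov chain with a random start fails to reach the equilibrium energy in subexponential time. Instead it should stall near a *threshold energy*, as in the theory of Cugliandolo and Kurchan [9]. This is the usual explanation for the failure of simulated annealing on random formulas.

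The rigorous evidence has been indirect. Typical solutions are known to lie in clusters that are separated by extensive energy barriers [1, 21]. Hence a chain that *starts inside* a cluster is slow to leave it. But this does not prevent a chain that starts at a random assignment from *descending into* a cluster. Such a chain is out of equilibrium, and it might travel through an exponentially small set of assignments that the Boltzmann distribution does not see.

Here we follow the chain from a random start for an exponentially long time and determine its energy throughout.

### 1.2. The main result

A *clause* on the variables $V=\{1,\dots,n\}$ consists of a set $K\subset V$ of size $k$ and a pattern in $\{\pm1\}^K$. An assignment $\sigma\in\{\pm1\}^V$ *violates* the clause if $\sigma|_K$ equals the pattern. This defines $k$-SAT. In NAE-$k$-SAT, the version of hypergraph 2-coloring with random signs, each pattern is identified with its negative. We treat both problems at once. In either case an assignment violates exactly one clause on each $K$. This is a fraction $q=2^{-k}$, respectively $q=2^{1-k}$, of all clauses.

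Fix $\rho>0$ and set
$$M=\rho\, n\ln k/k .$$
The random formula $\Phi$ contains each clause a Poisson number of times, independently, with mean $M/\binom nk$. Its expected clause density is therefore $\rho\,q^{-1}\ln k/k$. Let $H(\sigma)$ be the number of clauses of $\Phi$ that $\sigma$ violates. Then $\mathbb E H(\sigma)=M$, and we call
$$u(\sigma)=H(\sigma)/M$$
the *energy* of $\sigma$. The Boltzmann distribution $\pi_\beta$ is proportional to $e^{-\beta H}$.

Write $\sigma^F$ for $\sigma$ with the variables in $F$ flipped, and put $\Delta_v(\sigma)=H(\sigma^{v})-H(\sigma)$. A *schedule* is a nondecreasing function $\beta:[0,\infty)\to[0,\infty)$. The process $(X_t)$ starts from a uniformly random assignment. At time $t$ it flips each variable $v$ at rate $r_{\beta(t)}(\Delta_v(X_t))$, where
$$r_\beta(j)=\min\{1,e^{-\beta j}\}\quad\text{(Metropolis)}\qquad\text{or}\qquad r_\beta(j)=\frac1{1+e^{\beta j}}\quad\text{(Glauber)}.$$
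One unit of time corresponds to one sweep of $n$ attempted flips.

For $\rho>1$ define
$$u_*=(1-\rho^{-1/2})^2,\qquad \beta_d=-\ln u_* .$$
For $\rho\le1$ let $u_*=0$ and $\beta_d=\infty$. Finally, let
$$\bar u(\beta)=\max\{e^{-\beta},u_*\}.$$

**Theorem 1.1.** *For any $\rho,B,\varepsilon>0$ there are $c>0$ and $k_0$ such that the following holds for all $k\ge k_0$ and all sufficiently large $n$. With probability at least $1-e^{-cn/k}$, the formula $\Phi$ is such that for every schedule with values in $[0,B]$, with probability at least $1-e^{-cn/k}$ over the dynamics,*

(i) $u(X_t)\ge\bar u(\beta(t))-\varepsilon$ *for all* $0\le t\le e^{cn/k}$,

(ii) $u(X_t)\le\bar u(\beta(t-1))+\varepsilon$ *for all* $1\le t\le e^{cn/k}$.

The schedule may depend on $n$ and on $\Phi$. Since the error probabilities are exponentially small, the theorem also holds for formulas with exactly $\lceil M/q\rceil$ independent clauses.

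The main assertion is (i). Part (ii) shows that it is sharp: to leading order, exponentially slow annealing achieves no lower energy than a single sweep at the final temperature. For $\rho\le1$ the energy can be made arbitrarily small by choosing $\beta$ large, whereas for $\rho>1$ it cannot. The critical value $\rho=1$ is the shattering threshold [1]. In $k$-SAT it is also the density up to which the algorithm Fix is known to succeed [6].

The equilibrium energy is $e^{-\beta}+o_k(1)$ on both sides of $\beta_d$ (Proposition 3.6). Thus the dynamics attains it if and only if $\beta\le\beta_d$.

**Corollary 1.2.** *Let $\rho>1$ and $\beta>\beta_d$. There is $c>0$ such that for all large $k$, asymptotically almost surely (a.a.s.) as $n\to\infty$, the dynamics at constant inverse temperature $\beta$ satisfies*
$$\big\|\mathbb P[X_t\in\cdot\mid\Phi]-\pi_\beta\big\|_{\rm TV}\ge1-2e^{-cn/k}\qquad\text{for all }0\le t\le e^{cn/k}.$$

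### 1.3. Discussion and related work

#### 1.3.1. Why the dynamics stops

At a typical assignment of energy $u$, flipping a variable breaks about $\rho\ln k$ clauses and repairs about $u\rho\ln k$. Roughly $nk^{-\rho(1-\sqrt u)^2}$ variables can be flipped at no cost. It takes on the order of $n/k$ flips to renew the set of violated clauses. These two numbers balance at $u=u_*$.

The proof has two parts. First, for $u>u_*$ so many variables are mobile that their statistics are typical at every assignment the process can reach. We deduce that the process arrives at energy $u_*$ nearly uniformly distributed, on the exponential scale. Reversibility then limits how much further its law can concentrate: a descent by another $\eta$ multiplies the density by at most $e^{O(\eta)M}$.

Second, all but a fraction $e^{-\Omega(\varepsilon M)}$ of the assignments just below $u_*$ lie in a *trap*. This is a subcube that contains no assignment of energy below $u_*-\varepsilon/2$, and that the process cannot leave while its energy stays low. The exponent in this estimate does not deteriorate as $\eta\to0$. For small $\eta$, the process therefore misses the exceptional assignments.

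#### 1.3.2. Prior work on dynamics

Shattering [1, 21] and the inequalities of Montanari and Semerjian [17] concern chains that start in equilibrium or in the worst case. Overlap gap arguments rule out stable algorithms, in $k$-SAT for $\rho$ above approximately $4.911$ [4, 11]; see [10] for NAE-$k$-SAT. They do not apply to a chain that runs for polynomially many sweeps, because such a chain is not known to be stable.

The closest result for long runs on random formulas is that of Coja-Oghlan, Haqshenas and Hetterich [7]. They show that a different process, Walksat, needs exponential time at densities of order $2^k\ln^2k/k$. To our knowledge, no superpolynomial lower bound was known on the time that Metropolis or Glauber dynamics needs to reach the equilibrium energy of a random formula from a random start. Numerical studies of annealing on random instances include [2, 14].

In the pure spherical spin glass, Sellke [20] identified the threshold energy of low-temperature Langevin dynamics on bounded time scales. For the Ising $p$-spin glass, Kouraich and Warzel [15] list slow mixing from a random start as an open problem.

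Several ideas in our proof have precedents. Showing that the "gateways" to good solutions are rare goes back to Jerrum's work on cliques [13]. Chen, Mossel and Zadik [5] combined such an argument with time reversal to treat the Metropolis process started from the empty clique. Our first moment calculation exposes a sequence of sets one at a time, as do the overlap gap arguments of [4, 22]. The construction of traps resembles the whitening process used in [3].

#### 1.3.3. Scope

The numbers $\rho$ and $B$ are arbitrary, but they are fixed before $k$. In particular, the theorem does not cover a quench to $\beta=\infty$. For $\beta\le\beta_d$ we determine the energy but do not prove mixing. The proof uses the random signs, and we do not claim the result for hypergraph 2-coloring without signs.

## 2. Preliminaries and notation

We always take $k$ large in terms of all constants, and then $n$ large in terms of $k$. The symbol $o_k(1)$ denotes a quantity that tends to $0$ as $k\to\infty$. Constants hidden in $O(\cdot)$ do not depend on $k$ or $n$. Let
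$$\lambda=\rho\ln k=kM/n,\qquad I(x)=1-x+x\ln x .$$
The expected number of clauses that contain a given variable and that a given assignment violates is $\lambda$. We use the standard Chernoff bounds.

**Lemma 2.1** ([12], Chapter 2). *Let $Y$ be Poisson with mean $\mu$. Then $\mathbb P[Y\ge x\mu]\le e^{-\mu I(x)}$ for $x\ge1$, and $\mathbb P[Y\le x\mu]\le e^{-\mu I(x)}$ for $0\le x\le1$. In particular, $\mathbb P[Y\ge t]\le(e\mu/t)^t$ for $t>0$. If $Y$ is Poisson or binomial with mean $\mu$, then $\mathbb P[|Y-\mu|\ge t]\le2\exp(-t^2/(2\mu+t))$.*

The flip rates enter only through the properties
$$r_\beta(j)=e^{-\beta j}r_\beta(-j),\qquad \tfrac12\le r_\beta(j)\le1\ \text{ for } j\le0,\qquad r_\beta(j)e^{\gamma j}\le1\ \text{ for }0\le\gamma\le\beta. \tag{2.1}$$
Note also that $\bar u$ is nonincreasing and $1$-Lipschitz.

Call $\Phi$ *sparse* if every set of at most $n\sqrt{\ln k}/k$ variables entirely contains at most $3n\sqrt{\ln k}/k^2$ clauses of $\Phi$.

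**Lemma 2.2.** *The formula $\Phi$ is sparse with probability at least $1-e^{-n/k}$.*

*Proof.* Let $x=\sqrt{\ln k}/k$. The number of clauses inside a given set of size $\lfloor xn\rfloor$ is Poisson with mean at most $2^kx^kn$. It exceeds $3xn/k$ with probability at most $(k2^kx^{k-1})^{3xn/k}\le x^{2xn}$. There are at most $(e/x)^{xn}$ such sets, and $(ex)^{xn}\le e^{-n/k}$. ∎

## 3. Outline

*From now on $\rho,B>0$ and $0<\varepsilon<1$ are fixed, and all schedules take values in $[0,B]$.*

Put $C=B+9$ and $C_1=10B+11$. Choose $\eta>0$ small in terms of $\rho,B,\varepsilon$. Then choose $\alpha>0$ small in terms of these numbers and $\eta$. Set
$$s=\lfloor\alpha n/k\rfloor,\qquad c=\alpha/20,\qquad T=e^{cn/k}.$$
Call a probability *negligible* if it is at most $e^{-2cn/k}$. Since $M/(n/k)\to\infty$ with $k$, a bound of the form $n^{O(1)}Te^{-aM}$ with a constant $a>0$ is negligible.

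Let $\xi_u=\mathrm{Po}(\lambda)-\mathrm{Po}(u\lambda)$ be the difference of two independent Poisson variables. An assignment $\sigma$ of energy $u=u(\sigma)$ is *regular* if it has the following properties.

- **RG1.** $u\le C$.
- **RG2.** For every $g:\mathbb Z\to[0,1]$,
$$\Big|\sum_{v}g(\Delta_v(\sigma))-n\,\mathbb E g(\xi_u)\Big|\le\frac{n\,\mathbb E g(\xi_u)}{\ln k}+\frac{n\ln^7k}{k}.$$
- **RG3.** $|u(\sigma^F)-u|\le\eta$ whenever $|F|\le12s$.

In Section 4 we prove the following.

**Proposition 3.1.** *Any fixed assignment is irregular with probability at most $3e^{-(B+3)M}$.*

Let $\tau$ be the first time at which $X_t$ is irregular. Define
$$\Psi(b,u)=\max_{0\le x\le b}\int_0^x(\bar u(y)-u)\,dy .$$
The next two propositions hold for every formula and every schedule. They are proved in Section 5.

**Proposition 3.2.** *For every assignment $\sigma$ and every $b\ge0$,*
$$\mathbb P\big[X_t=\sigma\text{ for some }t\le T\wedge\tau\text{ with }\beta(t)\le b\big]\le2^{-n}\exp\big(M(\Psi(b,u(\sigma))+C_1\eta)\big).$$

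For $\bar u(b)\le u\le1$ we have $\Psi(b,u)=I(u)$. In that range the bound is essentially the reciprocal of the expected number of assignments of energy $u$.

**Proposition 3.3.** *Except with negligible probability, $u(X_t)\le\bar u(\beta(t-1))+4\eta$ for all $1\le t\le T$ such that $t<\tau$ and $\beta(t-1)\ge\eta$.*

To define traps, assume that $\rho>1$ and set
$$\theta=\beta_d/2,\qquad\kappa=\rho\eta(e^\theta-1)/3,\qquad\delta=\kappa/\theta,\qquad L=\lceil\rho\theta/(\kappa\alpha)\rceil .$$
We may assume $\kappa\le1$. Because $e^{-\theta}=\sqrt{u_*}$, we have
$$\rho\big(1-e^{-\theta}-u_*(e^\theta-1)\big)=\rho(1-\sqrt{u_*})^2=1. \tag{3.1}$$

Call an assignment $z$ *low* if $u(z)\le u_*-\eta$. For an assignment $y$ and a set $U\subset V$, let $Q(y,U)$ be the subcube of all assignments that agree with $y$ outside $U$. For $z\in Q(y,U)$ and $W\subset V\setminus U$ define
$$D_U(z,W)=\sum|K\cap W| .$$
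The sum ranges over the clauses of $\Phi$ whose variable set $K$ satisfies $|K\cap W|\ge2$ and $K\not\subset U\cup W$, and which are violated by $z^{W'}$ for some $W'\subset W$. Thus $D_U(z,W)$ measures the interaction between flips in $W$.

The subcube $Q(y,U)$ is *closed* if every low $z\in Q(y,U)$ satisfies two conditions.

- **TR1.** Fewer than $s$ variables $v\notin U$ have $\Delta_v(z)\le\delta\ln k$.
- **TR2.** $D_U(z,W)<\frac18\delta s\ln k$ for all $W\subset V\setminus U$ of size $12s$.

A *trap* is a closed subcube $Q(y,U)$ with $|U|\le12Ls$ in which every assignment has energy at least $u_*-\varepsilon/2$. A *gate* is an assignment of energy in $[u_*-3\eta,\,u_*-2\eta]$ that lies in no trap. Sections 6 and 7 establish that gates are rare and that traps hold the process.

**Proposition 3.4.** *Let $\rho>1$. For every fixed $y$ we have $\mathbb P[y\text{ is a gate}\mid H(y)]\le e^{-\theta\varepsilon M/5}$.*

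**Proposition 3.5.** *Let $\rho>1$ and let $\Phi$ be sparse. Suppose that $X_{t_0}$ lies in a trap and that $\beta(t_0)\ge3\theta/2$. Say that the process* escapes *if for some $t\in[t_0,t_0+T]$ we have $u(X_t)<u_*-\varepsilon$, while all assignments visited during $[t_0,t]$ are regular and have energy at most $u_*-2\eta$. The probability of an escape is at most $(1+nT)(3/4)^s$.*

*Proof of Theorem 1.1.* The variable $H(\sigma)$ is Poisson with mean $M$. Apply Markov's inequality together with Lemmas 2.1 and 2.2 and Propositions 3.1 and 3.4. With probability at least $1-e^{-cn/k}$, the formula is sparse and has the following properties.

- **F1.** At most $2^ne^{-(B+2)M}$ assignments are irregular.
- **F2.** For each integer $0\le h\le CM$, at most $2^ne^{-M(I(h/M)-\eta)}$ assignments have $H=h$.
- **F3.** If $\rho>1$, there are at most $2^ne^{-M(I(u_*)+\theta\varepsilon/5-\eta)}$ gates.

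Fix such a formula and a schedule. We discard a bounded number of events of negligible probability.

Since $\Psi(B,u)\le B$, Proposition 3.2 and F1 give $\mathbb P[\tau\le T]\le e^{-M}$. So we may assume $\tau>T$. By Proposition 3.2 and F2, a given energy level $u\le C$ is visited at a time $t\le T\wedge\tau$ with $\beta(t)\le b$ with probability at most
$$\exp\big(M(\Psi(b,u)-I(u)+(C_1+1)\eta)\big). \tag{3.2}$$
For $u\ge1+\varepsilon/2$ we have $\Psi(B,u)=0$ and $I(u)\ge I(1+\varepsilon/2)>0$. Hence we may assume that these levels are not visited. This proves (ii) when $\beta(t-1)<\eta$, and Proposition 3.3 proves it in the remaining case.

We turn to (i). If $b\le\beta_d$ and $u\le e^{-b}$, then
$$I(u)-\Psi(b,u)=e^{-b}-u+u\ln(ue^b)\ge(e^{-b}-u)^2/2 .$$
Apply (3.2) with $b=\min\{j\eta,\beta_d\}$ for $0\le j\le\lceil B/\eta\rceil$. Except with negligible probability, we obtain
$$u(X_t)\ge e^{-\beta(t)}-\eta-2\sqrt{(C_1+1)\eta}\qquad\text{for all }t\le T\text{ with }\beta(t)\le\beta_d . \tag{3.3}$$
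It remains to show that $u(X_t)\ge u_*-\varepsilon$ for all $t\le T$ when $\rho>1$.

For $u\ge u_*-3\eta$ we have
$$\Psi(B,u)\le\int_0^{\beta_d}(e^{-y}-u_*)\,dy+3B\eta=I(u_*)+3B\eta .$$
By Proposition 3.2 and F3, a gate is visited by time $T\wedge\tau$ with probability at most
$$\exp\big(M((C_1+3B+1)\eta-\theta\varepsilon/5)\big).$$
This is negligible by the choice of $\eta$. By F2, so is the probability that $u(X_0)\le u_*$.

The expected number of jumps by time $T$ is at most $nT$. Apply Proposition 3.5 and the strong Markov property at each jump time at which its hypotheses hold. The probability that one of these jumps is followed by an escape is at most $nT(1+nT)(3/4)^s$. This is negligible because $c=\alpha/20$.

Suppose that none of these events occurs, but that $u(X_t)<u_*-\varepsilon$ for some $t\le T$. Let $t_0\le t$ be the last time at which the process entered the set $\{u\le u_*-2\eta\}$. By RG3 we have $u(X_{t_0})\ge u_*-3\eta$. Since $X_{t_0}$ is not a gate, it lies in a trap. Moreover, $\beta(t_0)\ge3\theta/2$, for otherwise (3.3) would give $u(X_{t_0})>e^{-2\theta}=u_*$. Hence the jump at $t_0$ is followed by an escape, a contradiction. ∎

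The corollary requires one fact about equilibrium, which we prove in Section 8.

**Proposition 3.6.** *For fixed $\beta>0$ and large $k$, a.a.s. $\pi_\beta[\,|u-e^{-\beta}|>\varepsilon\,]\le e^{-\varepsilon^2M/4}$.*

*Proof of Corollary 1.2.* Take $B=\beta$ and $\varepsilon=(u_*-e^{-\beta})/3$. By Theorem 1.1, $X_t$ lies in $\{u\ge u_*-\varepsilon\}$ with probability at least $1-e^{-cn/k}$. By Proposition 3.6, this set has $\pi_\beta$-measure at most $e^{-cn/k}$. ∎

## 4. Regular assignments

*In this section we prove Proposition 3.1 and estimate the drift of the energy at regular assignments.*

### 4.1. Proof of Proposition 3.1

Fix $\sigma$. Since $I(C)\ge C\ge B+3$, property RG1 fails with probability at most $e^{-(B+3)M}$.

For RG3, let $|F|\le12s$. The difference $|H(\sigma^F)-H(\sigma)|$ is at most the number of clauses that meet $F$ and are violated by $\sigma$ or by $\sigma^F$. This number is Poisson with mean at most $2\lambda|F|\le24\alpha M$. There are at most $e^{M/\rho}$ choices of $F$. Hence, for small $\alpha$, RG3 fails with probability at most
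$$e^{M/\rho}(24e\alpha/\eta)^{\eta M}\le e^{-(B+3)M}.$$

For RG2, condition on $H(\sigma)=h=uM\le CM$. Write $\Delta_v(\sigma)=a'_v-a_v$. Here $a_v$ counts the clauses containing $v$ that $\sigma$ violates, and $a_v'$ counts those that $\sigma^v$ violates. For $k\ge3$, the clauses counted by different $a'_v$ are distinct, and $\sigma$ violates none of them. So the $a'_v$ are independent $\mathrm{Po}(\lambda)$ variables, independent of $(a_v)$.

The vector $(a_v)$ is the degree sequence of $h$ independent uniform $k$-sets. Its law can be obtained from independent $\mathrm{Po}(u\lambda)$ variables in two steps. First condition their sum to equal its mean $kh$, which gives the occupancy numbers of $kh$ balls in $n$ bins. Then condition each of $h$ consecutive groups of $k$ balls to occupy distinct bins. For fixed $k$, the first event has probability of order at least $n^{-1/2}$, and the second has probability bounded away from $0$. Thus, at the cost of a factor $n$ in the probabilities, we may treat the $\Delta_v(\sigma)$ as independent copies of $\xi_u$.

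Partition $\mathbb Z$ into the singletons $\{j\}$ with $|j|\le\ln^2k$ and one remaining class. The remaining class has probability at most $1/k$ under $\xi_u$. The number of $v$ with $\Delta_v(\sigma)$ in a given class is binomial, with mean $\mu$, say. By Lemma 2.1, it deviates from $\mu$ by more than $\mu/\ln k+n\ln^4k/k$ with probability at most $2\exp(-n\ln^3k/(3k))$. If no class deviates by that much, then summing over the classes gives RG2 for all $g$ simultaneously. Hence the conditional probability that RG2 fails is at most $e^{-(B+3)M}$. ∎

### 4.2. The drift above the threshold

For $0\le\gamma\le\beta$ put
$$\Lambda_{\beta,\gamma}(\sigma)=\sum_vr_\beta(\Delta_v(\sigma))\big(e^{\gamma\Delta_v(\sigma)}-1\big).$$
By (2.1) we always have $\Lambda_{\beta,\gamma}\le n$. Let $\omega=n\ln^2k/k$.

**Lemma 4.1.** *Let $\eta\le\gamma\le\beta$. If $\sigma$ is regular and $u(\sigma)\ge\bar u(\beta-\gamma)+\eta$, then $\Lambda_{\beta,\gamma}(\sigma)\le-\omega$.*

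*Proof.* Let $u=u(\sigma)$. Let $g_+$ and $g_-$ be the positive and negative parts of the function $j\mapsto r_\beta(j)(e^{\gamma j}-1)$. Both take values in $[0,1]$. For $j>0$,
$$g_+(j)=e^{-(\beta-\gamma)j}g_-(-j),\qquad\mathbb P[\xi_u=j]=u^{-j}\,\mathbb P[\xi_u=-j].$$
Since $e^{-(\beta-\gamma)}/u\le1-\eta/C$, it follows that
$$\mathbb Eg_+(\xi_u)\le(1-\eta/C)\,\mathbb Eg_-(\xi_u).$$

Next, $\mathbb Eg_-(\xi_u)\ge\frac12(1-e^{-\eta})\,\mathbb P[\xi_u<0]$, and this probability increases with $u$. Let $u_0=u_*+\eta<1$ and $j=\lfloor\lambda\sqrt{u_0}\rfloor$. By Stirling's formula,
$$\mathbb P[\xi_{u_0}<0]\ge\mathbb P[\mathrm{Po}(\lambda)=j]\;\mathbb P[\mathrm{Po}(u_0\lambda)=j+1]=k^{-\rho(1-\sqrt{u_0})^2+o_k(1)} .$$
Because $\rho(1-\sqrt{u_0})^2<1$, there is a constant $a>0$ with $\mathbb Eg_-(\xi_u)\ge k^{a-1}$. Applying RG2 to $g_+$ and $g_-$ yields
$$\Lambda_{\beta,\gamma}(\sigma)\le-\frac{\eta}{2C}\,nk^{a-1}+\frac{2n\ln^7k}k\le-\omega .\qquad∎$$

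## 5. The law of the process

*Throughout this section the formula and the schedule are fixed.*

### 5.1. Proof of Proposition 3.2

We construct a supersolution of the forward equation. The forward operator at inverse temperature $\beta$ is
$$\mathcal L^*_\beta f(\sigma)=\sum_v\big[f(\sigma^v)\,r_\beta(-\Delta_v(\sigma))-f(\sigma)\,r_\beta(\Delta_v(\sigma))\big].$$
For $x\ge0$ define
$$g_x(\sigma)=\exp\Big(M\int_0^x\big(\bar u(y)+9\eta-u(\sigma)\big)\,dy\Big).$$
This is a constant multiple of $e^{-xH(\sigma)}$. Hence (2.1) gives, for $0\le x\le\beta$,
$$\mathcal L_\beta^*g_x=\Lambda_{\beta,\beta-x}\,g_x,\qquad g_x(\sigma^v)\,r_\beta(-\Delta_v(\sigma))\le g_x(\sigma). \tag{5.1}$$
In particular, $\mathcal L^*_\beta g_\beta=0$. Let $\Gamma_\beta=\eta\mathbb Z\cap[0,\beta-\eta]$ and set
$$f_\beta=\begin{cases}\exp\big(\beta(CM-H)-\eta CM\big)&\text{if }\beta<\eta,\\[2pt] g_\beta+e^{5\eta^2M}\sum_{x\in\Gamma_\beta}g_x&\text{if }\beta\ge\eta.\end{cases}$$

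**Lemma 5.1.** *Let $\sigma$ be regular. Then:*

(a) $\mathcal L^*_\beta f_\beta(\sigma)\le f_\beta(\sigma)/T$ *for all* $\beta\in[0,B]$;

(b) *the function $\beta\mapsto e^\beta f_\beta(\sigma)$ is nondecreasing on $[0,B]$.*

*Proof.* Write $u=u(\sigma)$ and omit the argument $\sigma$.

(a) For $\beta<\eta$ the left-hand side vanishes. Let $\beta\ge\eta$ and $x\in\Gamma_\beta$. If $u\ge\bar u(x)+\eta$, then $\mathcal L_\beta^*g_x\le0$ by (5.1) and Lemma 4.1.

Suppose instead that $u<\bar u(x)+\eta$. Let $x'$ be the next element of $\Gamma_\beta\cup\{\beta\}$ after $x$, so that $\eta\le x'-x<2\eta$. On $[x,x']$ we have $\bar u(y)+9\eta-u\ge6\eta$. Thus $g_{x'}\ge e^{6\eta^2M}g_x$, and therefore
$$e^{5\eta^2M}\mathcal L_\beta^*g_x\le ne^{5\eta^2M}g_x\le ne^{-\eta^2M}f_\beta .$$
Summing over $x$ gives $\mathcal L^*_\beta f_\beta\le(B/\eta)\,ne^{-\eta^2M}f_\beta\le f_\beta/T$.

(b) On $[0,\eta)$ the function $f_\beta$ is nondecreasing by RG1, and $f_\beta\le1\le f_\eta$. On $[\eta,B]$ the sum over $\Gamma_\beta$ only gains terms as $\beta$ grows. So it suffices to show that $\partial_\beta g_\beta\ge-f_\beta$.

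We have $\partial_\beta g_\beta=M(\bar u(\beta)+9\eta-u)g_\beta$, which is negative only if $u>\bar u(\beta)+9\eta$. In that case let $x=\max\Gamma_\beta$. On $[x,\beta]$ we have $\bar u(y)+9\eta-u\le2\eta$. Hence $g_\beta\le e^{4\eta^2M}g_x\le e^{-\eta^2M}f_\beta$, and
$$\partial_\beta g_\beta\ge-CMe^{-\eta^2M}f_\beta\ge-f_\beta .\qquad∎$$

Let $p_t(\sigma)=2^n\,\mathbb P[X_t=\sigma,\ \tau>t]$. We claim that
$$p_t\le e^{\eta CM+t/T+\beta(t)}f_{\beta(t)} . \tag{5.2}$$
Only regular assignments need to be considered. At $t=0$ the claim follows from $f_0=e^{-\eta CM}$ and Lemma 5.1(b). On the regular assignments, $p_t$ solves the linear differential equation whose matrix is the restriction of $\mathcal L^*_{\beta(t)}$. This matrix has nonnegative off-diagonal entries. So Lemma 5.1(a) shows that (5.2) is preserved while $\beta(t)$ is constant, and Lemma 5.1(b) shows that it is preserved when $\beta(t)$ jumps. This proves (5.2) for step functions. A general schedule is a uniform limit from below of nondecreasing step functions, and (5.2) passes to the limit by Lemma 5.1(b).

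Now let $\sigma$ be arbitrary. By (5.2) and the inequality in (5.1), the probability flux into $\sigma$ at a time $t\le T$, from trajectories that have been regular so far, is at most
$$2^{-n}\,n\,e^{\eta CM+1+B}f_{\beta(t)}(\sigma).$$
If $\beta(t)\le b$, then
$$f_{\beta(t)}(\sigma)\le(B/\eta+1)\exp\big(M(\Psi(b,u(\sigma))+9B\eta+5\eta^2)\big).$$
The schedule is monotone. So the event in Proposition 3.2 requires either $X_0=\sigma$ or a jump into $\sigma$ at a time $t\le T\wedge\tau$ with $\beta(t)\le b$. Integrate the flux over these times and add $\mathbb P[X_0=\sigma]=2^{-n}$. Since $T\le e^{\eta M/2}$ and $C+9B=C_1-2$, the proposition follows. ∎

### 5.2. Proof of Proposition 3.3

Fix $b\in\eta\mathbb Z\cap[\eta,B]$. Let $t_b=\inf\{t:\beta(t)\ge b\}$, and assume that $t_b\le T-1$. Put
$$\ell=\bar u(b-\eta)+\eta,\qquad G=e^{\eta H},\qquad G_0=e^{\eta\ell M}.$$
At a time $t>t_b$, the generator of the process maps $G$ to $\Lambda_{\beta(t),\eta}G$. At a regular assignment this is at most $-\omega G$ if $u\ge\ell$, by Lemma 4.1, and at most $nG_0$ if $u<\ell$. In both cases it is at most $-\omega G+2nG_0$. Therefore
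$$\mathbb E\big[G(X_{t_b+1});\ \tau>t_b+1\big]\le e^{\eta CM-\omega}+2nG_0\le3nG_0 .$$

Stop the process at the first time from $t_b+1$ onward at which $u\ge\ell+\eta$, or at $T\wedge\tau$ if that is earlier. By Dynkin's formula, the expectation of $G$ at this time, on the event $\{\tau>t_b+1\}$, is at most $5nTG_0$. Hence, except with probability $5nTe^{-\eta^2M}$, we have $u(X_t)<\ell+\eta$ for all $t\in[t_b+1,T]$ with $t<\tau$. The sum of these probabilities over all $b$ is negligible.

Given $t$ as in the proposition, let $b$ be the largest multiple of $\eta$ not exceeding $\beta(t-1)$. Then $t\ge t_b+1$ and $\ell+\eta\le\bar u(\beta(t-1))+4\eta$. ∎

## 6. Gates are rare

*The aim of this section is to prove Proposition 3.4. We assume $\rho>1$, fix an assignment $y$, and write $Q_U=Q(y,U)$.*

### 6.1. Exposing a subcube

Call a clause *active* for $U$ if some $z\in Q_U$ violates it. If its variable set $K$ is not contained in $U$, then its *trace* is the pair $(K\cap U,\ z|_{K\cap U})$ and its *outer part* is $K\setminus U$. The trace does not depend on the choice of $z$. This is also true in the NAE case, because all $z\in Q_U$ agree on $K\setminus U$. If $K\subset U$, the trace is the clause itself.

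Let $\mathcal F_U$ be the $\sigma$-algebra generated by the numbers of active clauses of $\Phi$ with each trace. The following facts are immediate from the definitions and from the Poisson distribution of $\Phi$.

- $\mathcal F_\varnothing$ is generated by $H(y)$, and $\mathcal F_U\subset\mathcal F_{U'}$ for $U\subset U'$.
- $H(z)$ is $\mathcal F_U$-measurable for $z\in Q_U$, and $D_U(z,W)$ is $\mathcal F_{U\cup W}$-measurable.
- Given $\mathcal F_U$, the formula can be generated as follows. List the traces with their multiplicities. Give each one an independent, uniformly random outer part of the appropriate size in $V\setminus U$. Independently, add the inactive clauses with their original distribution.

Define the truncated Hamiltonian
$$\bar H=\min\{H,\lfloor(u_*-\eta)M\rfloor\}.$$
It equals $H$ on low assignments. Call a set $F$ *soft at $z$* if $z$ is low and $\Delta_v(z)\le\delta\ln k$ for all $v\in F$.

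There are about $k^{|F|}$ sets of a given size $|F|$ of order $n/k$. The next two lemmas give bounds that beat this number.

**Lemma 6.1.** *Let $|U|\le12Ls$, $z\in Q_U$ and $F\subset V\setminus U$ with $|F|\le12s$. Put $d=\bar H(z)-\bar H(z^F)$. Then:*

(a) $\mathbb P[F\text{ is soft at }z\mid\mathcal F_U]\le k^{-(1+\kappa)|F|}$;

(b) $\mathbb E[e^{\theta d}\,\mathbf 1\{d>0\}\mid\mathcal F_U]\le k^{-(1+\kappa)|F|}$;

(c) $\mathbb E[e^{2\theta d}\mid\mathcal F_U]\le k^{2\rho|F|}$.

*Proof.* All expectations are conditional on $\mathcal F_U$. For large $k$ we have $|U|\le\alpha n/2$. Before the outer parts are drawn, select $\bar H(z)$ of the clauses that $z$ violates. Let $A$ be the sum of $|K\cap F|$ over the selected clauses.

An outer part contains a given set $S\subset F$ with probability at most $((1+\alpha)k/n)^{|S|}$. For $t\ge0$, the expansion $e^{t|K\cap F|}=\sum_{S\subset K\cap F}(e^t-1)^{|S|}$ therefore gives
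$$\mathbb Ee^{tA}\le\exp\big((1+\alpha)(u_*-\eta)(e^t-1)\lambda|F|\big). \tag{6.1}$$

Let $A'$ count the clauses violated by $z^F$ that have $|K\cap F|=1$ and $K\not\subset U\cup F$. These clauses are inactive for $U$, because on $K\setminus U$ the assignment $z^F$ equals neither $y$ nor $-y$. Hence $A'$ is Poisson and independent of $A$. Its mean is
$$\frac{M|F|}{\binom nk}\left[\binom{n-|F|}{k-1}-\binom{|U|}{k-1}\right]\ge(1-13\alpha)\lambda|F| .$$
Combining this with (6.1), we obtain
$$\ln\mathbb Ee^{\theta(A-A')}\le-\rho\big[(1-13\alpha)(1-e^{-\theta})-(1+\alpha)(u_*-\eta)(e^\theta-1)\big]\,|F|\ln k .$$
By (3.1), the factor $\rho[\cdots]$ equals $1+3\kappa$ at $\alpha=0$. So for small $\alpha$,
$$\mathbb Ee^{\theta(A-A')}\le k^{-(1+2\kappa)|F|}. \tag{6.2}$$

If $z$ is low, then all the clauses it violates are selected, and $\sum_{v\in F}\Delta_v(z)\ge A'-A$. Thus (a) follows from (6.2), Markov's inequality and $\theta\delta=\kappa$.

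For every $z$ we have $H(z^F)\ge\bar H(z)-A+A'$. If $d>0$, then $\bar H(z^F)=H(z^F)$, and so $d\le A-A'$. Thus (b) follows from (6.2). It also follows that $d\le A$ in all cases. So (c) follows from (6.1) with $t=2\theta$, because $u_*e^{2\theta}=1$. ∎

**Lemma 6.2.** *Let $|U|\le12Ls$, $z\in Q_U$ and $W\subset V\setminus U$ with $|W|=12s$. Then*
$$\mathbb P\big[z\text{ is low and }D_U(z,W)\ge\tfrac18\delta s\ln k\ \big|\ \mathcal F_U\big]\le k^{-(2\rho+4)|W|}.$$

*Proof.* Condition on $\mathcal F_U$ and assume that $z$ is low. Let $x=13\alpha$, so that $k|W|/(n-|U|)\le x$. Define $t$ by $e^t=\alpha^{-1/2}$. Then $2xe^t\le1$ for small $\alpha$.

Suppose that a clause counted in $D_U(z,W)$ is active for $U$. It is violated both by some $z'\in Q_U$ and by some $z^{W'}$. These two assignments agree on the nonempty set $K\setminus(U\cup W)$, and hence on all of $K$. Therefore $K\cap W'=\varnothing$, and $z$ itself violates the clause.

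At most $M$ clauses are violated by $z$, and their outer parts are independent. Each of them contributes to $\mathbb Ee^{tD_U(z,W)}$ a factor of at most
$$1+\sum_{j\ge2}(xe^t)^j/j!\le1+(xe^t)^2 .$$
The numbers of inactive clauses counted in $D_U(z,W)$ with $|K\cap W|=j$ are independent Poisson variables, with means at most $M(2x)^j/j!$. Together they contribute a factor of at most $\exp(M(2xe^t)^2)$. Hence
$$\mathbb Ee^{tD_U(z,W)}\le\exp(5Mx^2e^{2t})=\exp(845\alpha M)\le k^{900\rho s}.$$
By Markov's inequality, the probability in question is at most $k^{s(900\rho-\delta\ln(1/\alpha)/16)}$. Since $\delta$ does not depend on $\alpha$, the assertion holds for small $\alpha$. ∎

### 6.2. Proof of Proposition 3.4

Condition on a value of $H(y)$ with $u_*-3\eta\le u(y)\le u_*-2\eta$. We try to grow a trap, starting from $U_0=\varnothing$. If $Q_{U_{j-1}}$ is not closed, then there are $z_j\in Q_{U_{j-1}}$ and $F_j\subset V\setminus U_{j-1}$ such that one of the following holds.

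1. $|F_j|=s$, and $F_j$ is soft at $z_j$.
2. $|F_j|=12s$, $z_j$ is low, and $D_{U_{j-1}}(z_j,F_j)\ge\frac18\delta s\ln k$.

We then put $U_j=U_{j-1}\cup F_j$. We stop when the subcube is closed, or after $L$ steps.

A *record* is a deterministic choice of the following data:

- a length $0\le\ell\le L$;
- disjoint sets $F_1,\dots,F_\ell$, each of size $s$ or $12s$, with unions $U_j=F_1\cup\dots\cup F_j$;
- assignments $z_j\in Q_{U_{j-1}}$ for $1\le j\le\ell$, and an assignment $w\in Q_{U_\ell}$.

Let $\mathcal A_j$ be the event that $(z_j,F_j)$ satisfies condition 1 or 2, according to the size of $F_j$. If $y$ is a gate, then there is a record for which all $\mathcal A_j$ occur and
$$\text{either}\qquad\ell=L\text{ and }w=y,\qquad\text{or}\qquad u(w)<u_*-\varepsilon/2 . \tag{6.3}$$

**Lemma 6.3.** *For every record,*
$$\mathbb E\big[\mathbf 1\{\mathcal A_1\cap\dots\cap\mathcal A_\ell\}\,e^{\theta(\bar H(y)-\bar H(w))}\ \big|\ \mathcal F_\varnothing\big]\le2^Lk^{-(1+\kappa)|U_\ell|}.$$

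*Proof.* Let $w_j$ agree with $w$ on $U_j$ and with $y$ elsewhere. Put $d_j=\bar H(w_{j-1})-\bar H(w_j)$. The random variable in the lemma is the product of the variables $Z_j=\mathbf 1\{\mathcal A_j\}e^{\theta d_j}$, and $Z_j$ is $\mathcal F_{U_j}$-measurable. So it suffices to show that
$$\mathbb E[Z_j\mid\mathcal F_{U_{j-1}}]\le2k^{-(1+\kappa)|F_j|}. \tag{6.4}$$
Let $F'$ be the set of variables in $F_j$ on which $w$ and $y$ differ, and let $F''=F_j\setminus F'$. Then $w_j=w_{j-1}^{F'}$.

Suppose that $|F_j|=s$. First condition on $\mathcal F_{U_{j-1}\cup F'}$, which determines $d_j$ and whether $F'$ is soft at $z_j$. By Lemma 6.1(a), the requirement that $F''$ be soft at $z_j$ gives a factor $k^{-(1+\kappa)|F''|}$. What remains is
$$\mathbf 1\{F'\text{ soft at }z_j\}\,e^{\theta d_j}\le\mathbf 1\{F'\text{ soft at }z_j\}+e^{\theta d_j}\,\mathbf 1\{d_j>0\}.$$
Apply Lemma 6.1(a) at $z_j$ and Lemma 6.1(b) at $w_{j-1}$. Given $\mathcal F_{U_{j-1}}$, the right-hand side has expectation at most $2k^{-(1+\kappa)|F'|}$. This proves (6.4).

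Now suppose that $|F_j|=12s$. By the Cauchy–Schwarz inequality and Lemmas 6.2 and 6.1(c), the left-hand side of (6.4) is at most
$$\big(k^{-(2\rho+4)|F_j|}\,k^{2\rho|F'|}\big)^{1/2}\le k^{-2|F_j|}.\qquad∎$$

We finish with a union bound over records. There are at most $2^{L+1}$ sequences of sizes $(|F_1|,\dots,|F_\ell|)$. For each of them, the number of records is at most
$$\prod_{j\le\ell}\binom n{|F_j|}\cdot2^{12Ls(L+1)}\le(2ek/\alpha)^{|U_\ell|}\,2^{12Ls(L+1)}=k^{|U_\ell|}\,e^{O(n/k)}.$$

By Lemma 6.3, the first alternative in (6.3) has total probability at most
$$e^{O(n/k)}k^{-\kappa Ls}\le e^{O(n/k)-\theta M/2}.$$
Under the second alternative, $\bar H(y)-\bar H(w)\ge(\varepsilon/2-3\eta)M\ge\varepsilon M/4$. By Lemma 6.3 and Markov's inequality, this alternative has total probability at most $e^{O(n/k)-\theta\varepsilon M/4}$. Since $n/k=o_k(1)M$, the sum of the two bounds is at most $e^{-\theta\varepsilon M/5}$. ∎

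## 7. Traps hold the process

*In this section we prove Proposition 3.5. We assume that $\rho>1$, that $\Phi$ is sparse, and that $Q=Q(y,U)$ is a trap.*

Every assignment can be written uniquely as $\sigma=z^F$ with $z\in Q$ and $F\subset V\setminus U$. Let $Y(\sigma)=|F|$ be its distance from $Q$.

**Lemma 7.1.** *Suppose that $\sigma$ is regular, $u(\sigma)\le u_*-2\eta$ and $10s\le Y(\sigma)\le11s$. Let $\beta\ge3\theta/2$. Then at $\sigma$ the total rate of the flips that decrease $Y$ is at least $4s$, and the total rate of those that increase $Y$ is at most $3s$.*

*Proof.* Write $\sigma=z^F$ as above. By RG3 the assignment $z$ is low, so TR1 and TR2 apply to it. For $v\notin U$ define
$$e_v=\begin{cases}|\Delta_v(\sigma)+\Delta_v(z)|&\text{if }v\in F,\\ |\Delta_v(\sigma)-\Delta_v(z)|&\text{if }v\notin F.\end{cases}$$
A clause contributes to $e_v$ only if it contains $v$ and a variable of $F\setminus\{v\}$, and is violated by one of $z,z^v,\sigma,\sigma^v$. Its contribution is then at most $2$.

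Let $F\subset W\subset V\setminus U$ with $|W|=12s$. For large $k$ we have $|U\cup W|\le n\sqrt{\ln k}/k$, so sparsity bounds the number of clauses inside $U\cup W$. Together with TR2 this gives
$$\sum_{v\in W}e_v\le2D_U(z,W)+\frac{6n\sqrt{\ln k}}k<\frac{\delta s\ln k}2 .$$
The set $W$ can be chosen to contain any $s$ given variables outside $U$. Hence fewer than $s$ variables $v\notin U$ have $e_v\ge\frac12\delta\ln k$.

Combining this with TR1, we see that all but at most $2s$ variables $v\notin U$ satisfy
$$\Delta_v(\sigma)<0\quad\text{if }v\in F,\qquad\qquad\Delta_v(\sigma)>\tfrac12\delta\ln k\quad\text{if }v\notin F .$$
By (2.1), $Y$ therefore decreases at rate at least $(10s-2s)/2=4s$.

Let $g(j)=e^{-\theta j}\mathbf 1\{j\ge0\}$. Since $\beta\ge3\theta/2$, the rate at which $Y$ increases is at most
$$2s+k^{-\theta\delta/4}\sum_vg(\Delta_v(\sigma)).$$
For $u\le u_*$, equation (3.1) gives
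$$\mathbb Eg(\xi_u)\le\mathbb Ee^{-\theta\xi_u}=\exp\big(-\lambda(1-e^{-\theta}-u(e^\theta-1))\big)\le1/k .$$
So RG2 yields $\sum_vg(\Delta_v(\sigma))\le2n\ln^7k/k$. For large $k$, the rate is at most $3s$. ∎

*Proof of Proposition 3.5.* Let $Q$ be a trap that contains $X_{t_0}$. By RG3, a regular assignment with $Y\le11s$ has energy at least $u_*-\varepsilon/2-\eta>u_*-\varepsilon$. Hence an escape requires $Y$ to reach $11s$ before the process leaves the set
$$\mathcal R=\{\sigma:\ \sigma\text{ is regular and }u(\sigma)\le u_*-2\eta\}.$$

Consider $G=(4/3)^{\max\{Y-10s,\,0\}}$, which equals $1$ at time $t_0$. At an assignment in $\mathcal R$ with $10s<Y<11s$, Lemma 7.1 shows that the generator applied to $G$ is at most $G\cdot(3s/3-4s/4)=0$. Where $Y\le10s$, it is at most $n$.

Stop the process when it leaves $\mathcal R$, when $Y=11s$, or at time $t_0+T$, whichever comes first. By Dynkin's formula, the expectation of $G$ at this time is at most $1+nT$. On the event of an escape, $G$ then equals $(4/3)^s$. Markov's inequality completes the proof. ∎

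## 8. The equilibrium energy

*In this section we prove Proposition 3.6 by a standard second moment argument.*

Let $Z=\sum_\sigma e^{-\beta H(\sigma)}$ and $x=1-e^{-\beta}$. A.a.s. the number $m$ of clauses satisfies $|m-M/q|\le n^{2/3}$. Condition on such a value of $m$. The clauses are then independent and uniform, and $\mathbb EZ=2^n(1-qx)^m$.

Let $q_2(a)$ be the probability that a random clause is violated by both of two assignments with inner product $an$. We always have $q_2(a)\le q$. Moreover, $q_2(a)/q$ is at most $(\frac{1+a}2)^k$ in $k$-SAT, and at most $(\frac{1+a}2)^k+(\frac{1-a}2)^k$ in NAE-$k$-SAT. In both cases,
$$q_2(a)\le q^2+qk\,(0.55)^{k-1}|a|\qquad\text{for }|a|\le0.1 .$$
Let $S$ be a sum of $n$ independent uniform signs. Then
$$\frac{\mathbb EZ^2}{(\mathbb EZ)^2}=\mathbb E\Big(1+\frac{x^2(q_2(S/n)-q^2)}{(1-qx)^2}\Big)^m\le\mathbb Ee^{3\lambda(0.55)^{k-1}|S|}+e^{3M}\,\mathbb P[|S|>0.1n].$$
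We have $\mathbb Ee^{t|S|}\le2e^{nt^2/2}$ and $\mathbb P[|S|>0.1n]\le2e^{-n/200}$. So the ratio is at most $\exp(0.31^kn)$ for large $k$. The Paley–Zygmund inequality gives
$$\mathbb P[Z\ge\mathbb EZ/2]\ge\tfrac14\exp(-0.31^kn).$$

Replacing one clause changes $\ln Z$ by at most $\beta$, and $m\le2^kn$. By Azuma's inequality,
$$\mathbb P\big[|\ln Z-\mathbb E\ln Z|\ge0.9^kn\big]\le2\exp(-0.4^kn).$$
Comparing the last two bounds shows that a.a.s.
$$\ln Z\ge\ln\mathbb EZ-3\cdot0.9^kn=n\ln2-xM-o_k(1)M. \tag{8.1}$$

On the other hand, without conditioning on $m$, Lemma 2.1 yields
$$\mathbb E\sum_{\sigma:\,|u(\sigma)-e^{-\beta}|>\varepsilon}e^{-\beta H(\sigma)}=2^ne^{-xM}\,\mathbb P\big[|\mathrm{Po}(e^{-\beta}M)-e^{-\beta}M|>\varepsilon M\big]\le2^{n+1}e^{-xM-\varepsilon^2M/3}.$$
Proposition 3.6 follows from Markov's inequality and (8.1). ∎
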